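\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Int}{int}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\title{On the classification of overtwisted\\ locally conformally symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A nondegenerate $2$-form $\omega$ is locally conformally symplectic (LCS) if $d\omega=\eta\wedge\omega$ for a closed $1$-form $\eta$, its Lee form. The product of a contact manifold with a circle carries such a form. We call an LCS manifold \emph{overtwisted} if it contains, up to a conformal factor, the product of an overtwisted contact ball with a circle.

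We classify overtwisted LCS structures on all closed manifolds of dimension at least four. Up to isotopy and conformal change, such a structure is determined by its Lee class, its twisted cohomology class up to a positive factor, and its homotopy class of almost complex structures. All values with nonzero Lee class occur. The classification follows from a parametric and relative $h$-principle, the LCS counterpart of the theorems of Eliashberg and Borman--Eliashberg--Murphy in contact topology.

As a consequence, every closed overtwisted LCS manifold contains every compact symplectic ball of its dimension. We also show that compact homogeneous LCS manifolds are never overtwisted, so that each of them carries a second, non-isomorphic LCS structure with the same three invariants.
\end{abstract}

\section{Introduction}\label{section1}

Let $M$ be a manifold of dimension $2n\ge4$ and $\eta$ a closed $1$-form on $M$. The operator $d_\eta\beta=d\beta-\eta\wedge\beta$ has square zero, and we write $H^*_\eta(M)$ for its cohomology. A nondegenerate $2$-form $\omega$ is \emph{$\eta$-symplectic} if
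\[
d_\eta\omega=0 .
\]
The pair $(\eta,\omega)$ is then a \emph{locally conformally symplectic} (LCS) structure with \emph{Lee form} $\eta$. A conformal change replaces it by $(\eta+df,e^f\omega)$. Two LCS forms are \emph{conformally isotopic} if $\phi^*\omega_1=e^f\omega_0$ for a function $f$ and a diffeomorphism $\phi$ isotopic to the identity. This relation has three evident invariants:
\begin{enumerate}
\item the Lee class $[\eta]\in H^1(M;\R)$;
\item the class $[\omega]\in H^2_\eta(M)$, up to a positive factor;
\item the \emph{formal class} of $\omega$, that is, its homotopy class among nondegenerate $2$-forms, or equivalently the homotopy class of a compatible almost complex structure.
\end{enumerate}

The subject goes back to Lee \cite{Lee} and Vaisman \cite{Vaisman}. Moser's stability theorem was adapted to it by Banyaga \cite{Banyaga} and by Bande and Kotschick \cite{BK}. On open manifolds, LCS structures obey Gromov's $h$-principle \cite{FF}. On closed manifolds, Eliashberg and Murphy \cite{EM} found in every formal class an LCS structure whose Lee class is some nonzero multiple of a given nonzero integral class. Bertelson and Meigniez \cite{BM} then realized all values of the three invariants with $[\eta]\ne0$. Both results rest on an existence theorem for symplectic cobordisms, and neither says when two structures are isotopic.

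The known descriptions of closed LCS manifolds assume additional structure. The basic example is the product of a contact manifold $(Y,\alpha)$ with $S^1=\R/\Z$, endowed with
\begin{equation}\label{eq:model}
\eta=a\,du,\qquad \omega_\alpha=d_\eta\alpha=d\alpha+a\,\alpha\wedge du,\qquad a>0 .
\end{equation}
Bazzoni and Marrero \cite{BaMa} showed that, under suitable hypotheses, a closed LCS manifold of the first kind is a mapping torus locally of this form. Boucetta \cite{Boucetta} recently proved that every compact homogeneous LCS manifold with nonzero Lee form is such a product, with $Y$ a Boothby--Wang circle bundle over a coadjoint orbit.

In this paper, we show that the model \eqref{eq:model} leads to a classification on \emph{every} closed manifold, with no symmetry assumption, when $Y$ is overtwisted in the sense of Eliashberg \cite{Eliashberg} and Borman--Eliashberg--Murphy \cite{BEM}.

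\begin{definition}\label{def:ot}
An LCS manifold is \emph{overtwisted} if one of its open subsets is conformally isomorphic to $(Y\times S^1,a\,du,\omega_\alpha)$ for some $a>0$ and some overtwisted contact manifold $(Y,\alpha)$, not necessarily compact. Otherwise it is \emph{tight}.
\end{definition}

Nothing is required of the size of $a$ or of the homotopy class of the circle. An overtwisted structure has nonzero Lee class. Conversely, any LCS structure with nonzero Lee class can be made overtwisted by a modification near a single loop that preserves the three invariants (see Section~\ref{section2} and Lemma~\ref{lem:move}).

Our method follows the scheme of Smale and Gromov \cite{PDR}, in which an $h$-principle is deduced from a covering homotopy property. The key observation is that near a generic loop of nonzero period in a hypersurface, the LCS manifold \emph{and the hypersurface} are simultaneously products with a circle. After an overtwisted piece has been carried to such a loop, a problem about the collar of the hypersurface becomes a problem in contact topology, and \cite{BEM} solves it. Solid tori around loops of nonzero period, with overtwisted slices, already appear in \cite{BM}, where they close up a cobordism. We do not use symplectic cobordisms, and dimension four is not an exception.

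Here are our results. Write $\mathcal J(M)$ for the set of formal classes on $M$.

\begin{theorem}[Classification of overtwisted LCS structures]\label{thm:class}
Let $M$ be a closed connected manifold of dimension $2n\ge4$ and $\eta$ a closed non-exact $1$-form. Taking the twisted cohomology class and the formal class gives a bijection
\[
\frac{\{\text{overtwisted $\eta$-symplectic forms on $M$}\}}{\text{conformal isotopy}}
\ \longrightarrow\ \bigl(H^2_\eta(M)/\R_{>0}\bigr)\times\mathcal J(M).
\]
\end{theorem}

The Lee form can be moved freely in its class by conformal changes, so this classifies all overtwisted LCS structures on $M$. Surjectivity is essentially the theorem of \cite{BM}; the new assertion is injectivity. It comes from the cases $k=0,1$ of the following theorem.

\begin{theorem}[Parametric and relative $h$-principle]\label{thm:hp}
Let $X$ be a connected manifold of dimension $2n\ge4$ without boundary, $\eta$ a closed $1$-form, and $\omega_*$ a $d_\eta$-closed $2$-form which is nondegenerate and overtwisted on the complement of a compact set $A$. Let $\Omega_p$, $p\in P=[0,1]^k$, $k\ge0$, be a smooth family of nondegenerate $2$-forms equal to $\omega_*$ outside $A$. Suppose that for $p$ near $\partial P$ we have $\Omega_p=\omega_*+d_\eta\lambda_p$, where $\lambda_p$ is a smooth family of $1$-forms supported in $A$.

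Then there is a smooth family of $1$-forms $\lambda'_p$, $p\in P$, supported in a common compact set and equal to $\lambda_p$ near $\partial P$, such that the forms $\omega_*+d_\eta\lambda'_p$ are nondegenerate. Moreover, this family of forms is homotopic to $(\Omega_p)$ through families of nondegenerate forms, with compact support and relative to $\partial P$.
\end{theorem}

When $X$ is closed, the hypothesis says that the forms $\Omega_p$ share an overtwisted piece. The case $k=0$ solves the extension problem for arbitrary germs. No convexity is required of the germ, and there is no volume constraint.

\begin{theorem}[Extension]\label{thm:ext}
Let $X$ be a connected manifold of dimension $2n\ge4$ without boundary, $\eta$ a closed non-exact $1$-form, and $\omega_*$ a $d_\eta$-closed $2$-form. Every nondegenerate $2$-form $\Omega$ equal to $\omega_*$ outside a compact set is homotopic, through nondegenerate forms and with compact support, to an overtwisted $\eta$-symplectic form $\omega_*+d_\eta\lambda$ with $\lambda$ compactly supported.
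\end{theorem}

\begin{theorem}[Equidimensional embeddings]\label{thm:emb}
Let $(M,\eta,\omega)$ be a closed connected overtwisted LCS manifold of dimension $2n\ge4$. Let $W\subset M$ be a compact domain with smooth boundary such that $M\setminus W$ is connected and $\eta$ is not exact on $M\setminus W$. Let $\sigma$ be an $\eta$-symplectic form on $W$ with the same twisted cohomology class and the same formal class as $\omega|_W$. Then the inclusion is isotopic to a conformal embedding $(W,\sigma)\to(M,\omega)$. In particular, the closed $2n$-ball with any symplectic form embeds conformally in $M$.
\end{theorem}

The last theorem shows that overtwistedness cannot be omitted from Theorem~\ref{thm:class}.

\begin{theorem}[Tight structures]\label{thm:tight}
The following closed connected LCS manifolds of dimension at least four are tight:
\begin{enumerate}
\item the products \eqref{eq:model} with $(Y,\alpha)$ strongly symplectically fillable, and in particular all compact homogeneous LCS manifolds with nonzero Lee form;
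\item the locally conformally K\"ahler manifolds whose universal cover is biholomorphic to a convex domain in $\CC^n$.
\end{enumerate}
\end{theorem}

\paragraph{Organization of the paper.}
Section~\ref{section2} sets up the twisted calculus and states the two $h$-principles that we use. Section~\ref{section3} gives normal forms along loops. In Section~\ref{section4} we extend deformations from the boundary of a solid torus to its interior; this is the main step. The theorems above are proved in Section~\ref{section5}, and Section~\ref{section6} contains examples.

\section{Twisted calculus and preliminary lemmas}\label{section2}

Throughout, $X$ is a manifold of dimension $2n\ge4$ with a closed $1$-form $\eta$. The \emph{period} of a loop is the integral of $\eta$ along it. Families are smooth and are parametrized by compact cubes, and ``near a set'' means on a neighborhood independent of the parameters. Concatenated homotopies are reparametrized so as to be smooth. Contact structures and contact embeddings are cooriented.

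\paragraph{Weighted maps.}
A \emph{weighted map} $c:(X',\eta')\to(X,\eta)$ is a smooth map together with a function $f$, its \emph{weight}, such that $c^*\eta=\eta'+df$. We put $c^\#\beta=e^{-f}c^*\beta$, so that $c^\#d_\eta=d_{\eta'}c^\#$. Weighted maps can be composed. An isotopy $\phi_t$ with $\phi_0=\id$, generated by vector fields $V_t$, is given the weight $\int_0^t\eta(V_s)\circ\phi_s\,ds$. Cartan's formula becomes
\begin{equation}\label{eq:cartan}
\frac{d}{dt}\phi_t^\#\beta=\phi_t^\#\bigl(d_\eta\iota_{V_t}\beta+\iota_{V_t}d_\eta\beta\bigr).
\end{equation}
This gives Moser's argument \cite{Banyaga,BK}: for a path $\omega_t$ of $\eta$-symplectic forms,
\begin{equation}\label{eq:moser}
\dot\omega_t=d_\eta\mu_t,\quad \iota_{V_t}\omega_t=-\mu_t
\qquad\Longrightarrow\qquad \phi_t^\#\omega_t=\omega_0
\end{equation}
wherever the flow is defined.

\begin{lemma}\label{lem:K}
On $Y\times S^1$, let $\eta=a\,du$ with $a>0$, let $\tau_t(w,u)=(w,u+t)$, and put
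\[
K\beta=-\int_0^\infty e^{-at}\,\tau_t^*\iota_{\partial_u}\beta\,dt .
\]
Then $d_\eta K+Kd_\eta=\id$. If $\beta$ vanishes at all points of a circle $\{w\}\times S^1$, then so does $K\beta$.
\end{lemma}

\begin{proof}
We have $\tau_t^\#=e^{-at}\tau_t^*$. Integrating \eqref{eq:cartan} from $0$ to $\infty$ gives the identity. The second assertion is clear from the formula.
\end{proof}

\paragraph{Paths of nondegenerate forms.}
Let $\Omega_s$, $s\in[0,1]$, be a path of nondegenerate $2$-forms. For a function $\chi:X\to[0,1]$ we write $\Omega_\chi$ for the nondegenerate form $x\mapsto(\Omega_{\chi(x)})_x$. Define endomorphisms $B_s$ of $TX$ by $\Omega_s(B_s\cdot,\cdot)=-\frac12\dot\Omega_s$. If bundle automorphisms $G_s$ solve the pointwise linear equation
\begin{equation}\label{eq:G}
\dot G_s=B_sG_s,
\end{equation}
then $G_s^*\Omega_s$ is independent of $s$. In particular, a symplectic trivialization of $(TX,\Omega_0)$ is \emph{carried along} the path, and it does not change at the points where the path is constant.

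\paragraph{Contact structures and tubes.}
An almost contact structure in dimension $2n-1$ is represented by a $1$-form and a $2$-form $(\alpha,\varpi)$ with $\alpha\wedge\varpi^{n-1}\ne0$. We use overtwistedness through the following statement, which is contained in \cite[Theorems 1.1, 1.2 and Corollary 1.4]{BEM} and goes back to \cite{Eliashberg} in dimension three.

\begin{theorem}[Borman--Eliashberg--Murphy]\label{thm:BEM}
Let $Y$ be a manifold of odd dimension at least three and $A\subset Y$ a closed subset.
\begin{enumerate}
\item[(a)] An almost contact structure which is contact near $A$ is homotopic, relative to a neighborhood of $A$, to a contact structure. If $Y\setminus A$ is nonempty and connected, the latter can be chosen overtwisted on $Y\setminus A$.
\item[(b)] Suppose that $Y\setminus A$ is connected. If two contact structures are overtwisted on $Y\setminus A$ and are homotopic as almost contact structures relative to a neighborhood of $A$, then they are homotopic as contact structures relative to a neighborhood of $A$.
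\item[(c)] An open ball with any contact structure embeds in every overtwisted contact manifold of the same dimension.
\end{enumerate}
\end{theorem}

The forms defining a given cooriented contact structure form a convex set, so (a) and (b) hold for contact forms as well.

On $\R^{2n-1}$, with coordinates $w=(x,y,z)\in\R^{n-1}\times\R^{n-1}\times\R$, put
\[
\alpha_\st=dz+\sum_i y_i\,dx_i,\qquad \omega_\st=\omega_{\alpha_\st},\qquad I_r=[-r,r]^{2n-1},\qquad D_r=\{|w|\le r\}.
\]
The dilation $\delta_r(x,y,z,u)=(rx,ry,r^2z,u)$, with weight $2\log r$, satisfies $\delta_r^\#\omega_\st=\omega_\st$. By Theorem~\ref{thm:BEM}(a), we can fix a contact form $\alpha_\ot$ which is overtwisted on $\Int I_1$ and is obtained from $\alpha_\st$ by a homotopy of almost contact structures compactly supported in $\Int I_1\setminus\{0\}$.

Let $\Omega$ be a nondegenerate $2$-form on $X$ and $(Y,\alpha)$ a contact manifold of dimension $2n-1$. A \emph{tube} for $\Omega$, of type $(Y,\alpha)$ and period $a>0$, is a weighted embedding
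\[
c:(Y\times S^1,a\,du)\longrightarrow(X,\eta)\qquad\text{with}\qquad c^\#\Omega=\omega_\alpha .
\]
When $Y$ is a cube or a ball, this is understood to hold near $Y\times S^1$, and the loop $c(0,\cdot)$ is the \emph{core}. A tube is \emph{standard} if its type is $(I_r,\alpha_\st)$, and is a \emph{Lutz tube} if its type is $(I_1,\alpha_\ot)$.

If $j:Y'\to Y$ is an equidimensional embedding with $j^*\alpha=e^g\alpha'$, then
\begin{equation}\label{eq:subtube}
(w,u)\longmapsto\bigl(j(w),\,u+g(w)/a\bigr),\qquad\text{with weight } g,
\end{equation}
is a tube of type $(Y',\alpha')$ in $Y\times S^1$. Hence, by Theorem~\ref{thm:BEM}(c), a tube of overtwisted type contains tubes modelled on every contact ball. In particular, it contains any finite number of disjoint Lutz tubes of the form \eqref{eq:subtube}.

If $c:I_1\times S^1\to X$ is a standard tube for $\Omega$, the \emph{twist} $\Tw(\Omega,c)$ is the form which equals $\Omega$ outside the image of $c$ and satisfies $c^\#\Tw(\Omega,c)=\omega_{\alpha_\ot}$. It depends smoothly on $(\Omega,c)$, and it differs from $\Omega$ by $d_\eta$ of a compactly supported form. An almost contact structure $(\alpha,\varpi)$ gives the nondegenerate form $\varpi+a\,\alpha\wedge du$. Therefore $\Tw(\Omega,c)$ is homotopic to $\Omega$ through nondegenerate forms, by a homotopy supported in the tube and away from its core.

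\paragraph{Formal solutions.}
Fix a $d_\eta$-closed reference form $\omega_*$. A \emph{formal solution} is a pair $(\Omega,\lambda)$ consisting of a nondegenerate $2$-form and an arbitrary $1$-form. It is \emph{holonomic} on a set if $\Omega=\omega_*+d_\eta\lambda$ there. The next lemma is Gromov's $h$-principle in the form that we need; compare \cite{FF}.

\begin{lemma}\label{lem:gromov}
Let $(\Omega_p,\lambda_p)$, $p\in P$, be formal solutions which are holonomic on $X$ for $p$ near $\partial P$. The following deformations exist and are constant for $p$ near $\partial P$.
\begin{enumerate}
\item[(a)] Let $T\subset X$ be a compact polyhedron of positive codimension, and suppose that the family is holonomic near a subpolyhedron $T_0$, possibly empty. Then it can be made holonomic near $T$ by a deformation which is supported in a given neighborhood of $T$ and constant near $T_0$.
\item[(b)] Let $W\subset X$ be a compact connected domain with smooth boundary, and suppose that the family is holonomic near $\partial W$. Let $E\subset\Int W$ be a nonempty open set. Then the family can be made holonomic on $W\setminus E$ by a deformation compactly supported in $\Int W$.
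\end{enumerate}
\end{lemma}

\begin{proof}
An isotopy $\phi_t$ generated by $V_t$ pulls back formal solutions by
\[
(\Omega,\lambda)\longmapsto\Bigl(\phi_t^\#\Omega,\ \phi_t^\#\lambda+\int_0^t\phi_s^\#\iota_{V_s}\omega_*\,ds\Bigr).
\]
By \eqref{eq:cartan}, the new pair is holonomic at $x$ if the old one is holonomic at $\phi_t(x)$.

(a) Adding to $j^1\lambda_p$ a term linear in $\Omega_p-\omega_*-d_\eta\lambda_p$, we obtain a section of $J^1(T^*X)$ which is sent to $\Omega_p$ by the bundle map $j^1\lambda\mapsto\omega_*+d_\eta\lambda$. We apply the parametric holonomic approximation theorem \cite[Theorem 3.1.2]{EMi} to these sections. It gives $C^0$-small isotopies $h_p^t$, and $1$-forms $\tilde\lambda_p$ near $h_p^1(T)$ whose $1$-jets are arbitrarily $C^0$-close to the sections, with $h^t_p=\id$ and $\tilde\lambda_p=\lambda_p$ near $T_0$ and for $p$ near $\partial P$. Thus $\omega_*+d_\eta\tilde\lambda_p$ is $C^0$-close to $\Omega_p$. Linear interpolation towards $(\omega_*+d_\eta\tilde\lambda_p,\tilde\lambda_p)$, with a cutoff, makes the family holonomic near $h^1_p(T)$. We then pull back by $h_p^t$.

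(b) Apply (a) to the codimension-one skeleton of a triangulation of $W$, with $T_0=\partial W$. The family is then holonomic on $W$ outside finitely many disjoint closed balls. Choose an isotopy $\phi_t$, compactly supported in $\Int W$, such that $\phi_1(E)$ contains these balls. Pull back by $\phi_{t\kappa(p)}$, where $\kappa:P\to[0,1]$ vanishes near $\partial P$ and equals $1$ at every $p$ for which the pair is not holonomic on $X$.
\end{proof}

\section{Local structure of LCS manifolds along a loop}\label{section3}

The two lemmas of this section are neighborhood theorems of Darboux--Weinstein type; see \cite{CM,OS} for other such theorems in LCS geometry. We need to keep track of parameters, of a hypersurface, and of one integer invariant.

Let $\Omega$ be nondegenerate, and let $\gamma:S^1\to X$ be an embedded loop of period $a>0$ with a weight $f$, so that $\gamma^*\eta=a\,du+df$. A \emph{frame} along $\gamma$ is a smooth family of linear isomorphisms
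\[
F_u:T_{(0,u)}(\R^{2n-1}\times S^1)\longrightarrow T_{\gamma(u)}X,\qquad
F_u\partial_u=\dot\gamma(u),\qquad F_u^*\Omega=e^{f(u)}\omega_\st .
\]
Frames are the sections of a principal bundle whose group $\Gamma\subset\Sp(2n,\R)$ is the stabilizer of a nonzero vector. Since $\Sp(2n,\R)/\Gamma=\R^{2n}\setminus\{0\}$ is $2$-connected, $\Gamma$ is connected and
\begin{equation}\label{eq:pi1}
\pi_1(\Gamma)\simeq\pi_1(\Sp(2n,\R))\simeq\Z .
\end{equation}
In particular, frames exist. Given a symplectic trivialization of $(TX,\Omega)$ along $\gamma$, the maps $e^{-f(u)/2}F_u$ form a loop in $\Sp(2n,\R)$. We call its class in $\Z$ the \emph{index} of the frame. The differential of a standard tube or of a Lutz tube along its core is a frame, and this defines the index of the tube.

Given a frame and a Riemannian metric, the map
\begin{equation}\label{eq:b}
b(w,u)=\exp_{\gamma(u)}(F_uw)
\end{equation}
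is an embedding near $\{0\}\times S^1$. The weight $f$ extends uniquely to a weight of $b$, and $b^\#\Omega-\omega_\st$ vanishes at all points of $\{0\}\times S^1$.

\begin{lemma}[Existence and isotopy of standard tubes]\label{lem:move}\leavevmode
\begin{enumerate}
\item[(a)] In an LCS manifold, every embedded loop of positive period is the core of a standard tube defined on $I_1\times S^1$.
\item[(b)] Let $\omega_p$, $p\in Q$, be $\eta$-symplectic forms on $X$, where $Q$ is a cube, and let $c^0_p,c^1_p:I_1\times S^1\to X$ be families of standard tubes for $\omega_p$. Suppose that, for some $p_0\in Q$, the tubes $c^0_{p_0}$ and $c^1_{p_0}$ have freely homotopic cores and have the same index with respect to a symplectic trivialization of $(TX,\omega_{p_0})$. Then there is a family $c_p^t:I_1\times S^1\to X$, $t\in[0,1]$, of standard tubes for $\omega_p$ joining $c_p^0$ to $c_p^1$.
\end{enumerate}
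\end{lemma}

\begin{proof}
(a) Take $b$ as in \eqref{eq:b} and put $\beta=b^\#\omega-\omega_\st$. By Lemma~\ref{lem:K}, $\beta=d_\eta K\beta$ and $K\beta$ vanishes along the core. The Moser flow $\phi_s$ of the path $\omega_\st+s\beta$, with primitive $K\beta$, therefore fixes the core and is defined near it for $s\in[0,1]$. For small $r$, the map $b\circ\phi_1\circ\delta_r$ is the required tube.

(b) In dimension at least four, a generic homotopy of loops is an isotopy. Since $Q$ is contractible, we obtain a family of embedded loops $\gamma_p^t$ joining the cores of $c^0_p$ and $c_p^1$. Their weights are unique up to additive constants, and we choose them to agree with the given ones for $t=0,1$.

The differentials of the given tubes define a section, over $Q\times\{0,1\}\times S^1$, of a principal $\Gamma$-bundle on $Q\times[0,1]\times S^1$. As $\Gamma$ is connected and $Q$ is contractible, the only obstruction to extending this section lies in $\pi_1(\Gamma)$. Under \eqref{eq:pi1} it is the difference of the two indices, so it vanishes. We obtain frames along all the loops $\gamma^t_p$.

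For $t=0,1$, the tube $c_p^t$ has the form $\exp_{\gamma_p^t(u)}(F_uw+O(|w|^2))$ near the core. Extending these remainders to all $t$ and inserting them in \eqref{eq:b}, we get embeddings $b_p^t$ which equal $c_p^t$ near the core for $t=0,1$. Now apply the construction in (a), with one value of $r\le1$ for all $(p,t)$. For $t=0,1$ we have $\beta=0$, so the resulting family of standard tubes joins $c^0_p\circ\delta_r$ to $c^1_p\circ\delta_r$. These are joined to $c_p^0$ and $c_p^1$ by increasing $r$ to $1$.
\end{proof}

Let now $N\subset X$ be a domain with smooth compact boundary $\Sigma$, and let $C$ be a compact tubular neighborhood of $\Sigma$. A standard tube $c$ is \emph{adapted} to $N$ if $c^{-1}(N)=\{y_1\le0\}$. In an adapted tube, both the LCS structure and the hypersurface $\Sigma$ are invariant under rotation of the circle.

\begin{lemma}[Adapted tubes]\label{lem:adapted}
Let $\sigma$ be an $\eta$-symplectic form on $C$, with $(TX,\sigma)$ symplectically trivialized along $\Sigma$. Let $q$ be a point on a loop in $\Sigma$ of period $a>0$. Then there exist an open neighborhood $O$ of $q$ in $X$, a convex $C^\infty$-open neighborhood $\mathcal U$ of $\sigma$ in the space of $\eta$-symplectic forms on $C$, and adapted tubes
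\[
c_{\sigma'}:I_2\times S^1\longrightarrow C\quad\text{for }\sigma',\qquad \sigma'\in\mathcal U,
\]
which depend smoothly on $\sigma'$, have period $a$ and index zero, and satisfy $O\subset c_{\sigma'}(I_1\times S^1)$. Here the trivialization is carried along the segment from $\sigma$ to $\sigma'$.
\end{lemma}

\begin{proof}
\textbf{1. A Moser flow preserving a hypersurface.}
Put $\Pi=\{y_1=0\}\subset\R^{2n-1}\times S^1$. Let $\beta$ be a $d_\eta$-closed $2$-form on a set $I_r\times S^1$ such that $\omega_s=\omega_\st+s\beta$ is nondegenerate for $s\in[0,1]$. Along $\Pi$, define $R_s$ by $\iota_{R_s}\omega_s=-dy_1$. This vector field is tangent to $\Pi$, and $R_0=\partial_{x_1}$. On $\Pi$, consider the linear ordinary differential equation
\begin{equation}\label{eq:ode}
R_sh_s-\eta(R_s)h_s=(K\beta)(R_s),\qquad h_s=0\ \text{ on }\ \Pi\cap\{x_1=0\}.
\end{equation}
Where its solution is defined, extend it independently of $y_1$ and put $\mu_s=K\beta-d_\eta h_s$. Then $d_\eta\mu_s=\beta$, and $\mu_s(R_s)=0$ along $\Pi$. The vector field $V_s$ of \eqref{eq:moser} therefore satisfies, along $\Pi$,
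\[
dy_1(V_s)=\omega_s(V_s,R_s)=-\mu_s(R_s)=0 .
\]
Its flow $\phi_s$ preserves $\Pi$ and each of its sides, and $\phi_s^\#\omega_s=\omega_\st$.

\medskip\noindent
\textbf{2. A frame of index zero.}
Write $N=\{\rho\le0\}$ with $d\rho\ne0$ on $\Sigma$, and define $R$ along $\Sigma$ by $\iota_R\sigma=-d\rho$. Since $\dim\Sigma\ge3$, general position gives an embedded loop $\gamma\subset\Sigma$ through $q$, of period $a$ and nowhere tangent to $R$. The pairs $(\partial_u,\partial_{x_1})$ and $(\dot\gamma,R)$ span isotropic planes. Hence the frames satisfying $F_u\partial_{x_1}=R$ are the sections of a principal bundle whose group is the pointwise stabilizer of an isotropic plane. This group is connected, being an extension of $\Sp(2n-4,\R)$ by a unipotent group, so such frames exist. They satisfy $F_u^*d\rho=e^{f(u)}dy_1$.

If $n\ge3$, the map $\pi_1(\Sp(2n-4,\R))\to\pi_1(\Sp(2n,\R))$ is onto, and we can choose the frame of index zero.

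If $n=2$, we change the loop instead. The symplectic bundle $TX|_\Sigma$ is the sum of a plane bundle trivialized by $R$ and of the plane bundle $T\Sigma/\R R$. The index of the frame changes by one when the section $\dot\gamma$ of $T\Sigma/\R R$ makes one more full turn. In a flow box of $R$ away from $q$, the projection of $\gamma$ along $R$ is an immersed plane arc. Insert a small curl of either sign in this arc, and separate the two branches at the crossing by displacing one of them along $R$. The new loop is embedded, nowhere tangent to $R$ and homotopic to $\gamma$, and the index has changed by $\pm1$. Repeating this, we reach index zero.

\medskip\noindent
\textbf{3. An adapted tube for $\sigma$.}
Define $b$ by \eqref{eq:b}, using a metric for which $\Sigma$ is totally geodesic. Then $b^{-1}(N)=\{y_1\le0\}$ near the core. Apply Step 1 to $\beta=b^\#\sigma-\omega_\st$. Along the core we have $\beta=0$, $K\beta=0$ and $R_s=\partial_{x_1}$. Thus \eqref{eq:ode} has a solution near the core, and $h_s$ and $dh_s$ vanish on the core. So does $V_s$, and $\phi_s$ is defined near the core for $s\in[0,1]$.

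For small $r$, the map $c=b\circ\phi_1\circ\delta_r$ is an adapted tube $I_3\times S^1\to\Int C$ whose core passes through $q$. Varying $s$ and $r$ joins its frame to $F$ through frames, so its index is zero.

\medskip\noindent
\textbf{4. Nearby forms.}
Apply Step 1 to $\beta=c^\#\sigma'-\omega_\st$ on $I_3\times S^1$. If $\sigma'$ is sufficiently $C^\infty$-close to $\sigma$, then $R_s$ is close to $\partial_{x_1}$, so $h_s$ is defined and $C^1$-small on $I_{5/2}\times S^1$, and $V_s$ is small there. Consequently $\phi_1$ is defined near $I_2\times S^1$, and $\phi_1(I_1\times S^1)\supset I_{1/2}\times S^1$. Put $c_{\sigma'}=c\circ\phi_1$ and $O=c(\Int I_{1/2}\times S^1)$. No choices were made, so $c_{\sigma'}$ depends smoothly on $\sigma'$. Since $c_\sigma=c$, its index is zero by continuity.
\end{proof}

\section{Global extension of boundary deformations}\label{section4}

Throughout this section we work in $D_4\times S^1$ with $\eta=a\,du$, $a>0$, and we put
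\[
Z=D_1\times S^1,\qquad N=D_3\times S^1,\qquad \Sigma=\partial N,\qquad C=\{3-\delta\le|w|\le3+\delta\}\times S^1,
\]
where $0<\delta<1$. We want to extend a deformation of an LCS structure from a neighborhood of $\Sigma$ to all of $N$.

A small deformation can be extended with a cutoff function. The difficulty is that the extension agrees with the prescribed forms only on a thinner collar, so that the admissible steps become smaller and smaller. The following lemma restores the agreement on a region of definite size, however thin the collar has become. Each application uses up one Lutz tube.

\begin{lemma}[Restoring the collar]\label{lem:key}
Let $X$ be obtained from $\Int N$ by removing finitely many disjoint subsets of $Z$ of the form $(\text{embedded cube})\times S^1$. For $p$ in a cube $Q$, suppose that we are given
\begin{itemize}
\item $\eta$-symplectic forms $\omega_p$ on $N$ and $\sigma_p$ on $C$ which agree near $\Sigma$;
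\item tubes $c_p:I_2\times S^1\to C$ for $\sigma_p$, adapted to $N$;
\item a Lutz tube $\ell:I_1\times S^1\to X\cap Z$ common to all the $\omega_p$.
\end{itemize}
Assume that $c_p$ and $\ell$ have period $a$, and index zero with respect to a symplectic trivialization of $(TN,\omega_p)$. Then there is a family $\omega_{p,t}$, $t\in[0,1]$, of $\eta$-symplectic forms on $N$, equal to $\omega_p$ for $t=0$ and outside a compact subset of $X$, such that
\[
\omega_{p,1}=\sigma_p\quad\text{on}\quad N\cap c_p(I_1\times S^1).
\]
\end{lemma}

\begin{proof}
Put $H_r=I_r\cap\{y_1\le0\}$. We deform $\omega_p$ three times, keeping the same notation for it and carrying the trivialization along.

\medskip\noindent
\textbf{1. Stretching the collar.}
There is $\varepsilon>0$ such that $c_p^\#\omega_p=\omega_\st$ on $\{-\varepsilon\le y_1\le0\}$ for all $p$. Choose an isotopy $\psi_t$ of $\R^{2n-1}$, compactly supported in $\Int H_2$ and moving points in the $y_1$-direction, such that
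\[
\psi_1(H_{3/2})\subset\{-\varepsilon<y_1\le0\}.
\]
The contact forms $\alpha_t=\psi_t^*\alpha_\st$ are equal to $\alpha_\st$ near $\{y_1=0\}$. Pull $\omega_p$ back by the weighted isotopy $c_p\circ(\psi_t\times\id)\circ c_p^{-1}$, extended by the identity. After this deformation,
\begin{equation}\label{eq:invariant}
c_p^\#\omega_p=\omega_{\alpha_1}\quad\text{on }H_{3/2}\times S^1 .
\end{equation}

\medskip\noindent
\textbf{2. Bringing in the Lutz tube.}
Put $Y=\Int H_{3/2}$. By Darboux's theorem there is an embedding $j:I_1\to Y\setminus H_{5/4}$ with $j^*\alpha_1=r^2\alpha_\st$ for some $r>0$. Giving $j\times\id$ the weight $2\log r$, we obtain standard tubes $c_p^1=c_p\circ(j\times\id)$ for $\omega_p$.

These tubes have index zero. Indeed, the form \eqref{eq:invariant} has a rotation-invariant symplectic trivialization, for which both $c_p$ and $c_p^1$ have index zero. Their cores are homotopic in $c_p(H_{3/2}\times S^1)$, so their indices agree for every trivialization. The index of $c_p$ did not change in Step 1, because its core lies in $\Sigma$.

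Let $\omega_p^-$ be obtained from $\omega_p$ by replacing $\omega_{\alpha_\ot}$ with $\omega_\st$ in the tube $\ell$. Then $\ell$ and $c^1_p$ are standard tubes for $\omega^-_p$, and $\omega_p=\Tw(\omega_p^-,\ell)$. The forms $\omega_p$ and $\omega_p^-$ are joined by a path of nondegenerate forms which is constant near both cores, so both tubes have index zero for $\omega^-_p$. Since $2n-1\ge3$, we have $\pi_1(X)=\Z$, and the two cores are freely homotopic in $X$ because they have the same period.

Lemma~\ref{lem:move}(b) now gives standard tubes $c_p^t$ for $\omega_p^-$ in $X$, joining $\ell$ to $c_p^1$. Deform $\omega_p$ through the $\eta$-symplectic forms $\Tw(\omega_p^-,c_p^t)$. After this deformation,
\[
c_p^\#\omega_p=\omega_{\alpha'}\quad\text{on }H_{3/2}\times S^1,
\]
where $\alpha'=\alpha_1$ outside $j(I_1)$ and $j^*\alpha'=r^2\alpha_\ot$. The contact form $\alpha'$ is overtwisted and does not depend on $p$.

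\medskip\noindent
\textbf{3. The contact deformation.}
Choose $\chi:Y\to[0,1]$ equal to $1$ near $Y\cap H_1$ and with support in $Y\cap\Int I_{5/4}$. Define almost contact structures $\zeta_t$ on $Y$ as follows. At a point $w\in H_{5/4}$, let $\zeta_t$ be the value at $w$ of $(\alpha_s,d\alpha_s)$ for $s=1-t\chi(w)$. Elsewhere, let $\zeta_t=(\alpha',d\alpha')$. Then $\zeta_0$ is given by $\alpha'$, and $\zeta_1$ is given by $\alpha_\st$ near $Y\cap H_1$. Since $\alpha_s=\alpha_\st$ near $\{y_1=0\}$, this homotopy has compact support in $Y$.

Let $Y'$ be an open box, relatively compact in $Y$, which contains this support and $j(I_1)$. Apply Theorem~\ref{thm:BEM}(a) to $\zeta_1$ and the closed set
\[
(Y\cap H_1)\cup j(I_1)\cup(Y\setminus Y').
\]
We obtain a contact form $\alpha''$ which equals $\alpha_\st$ on $Y\cap H_1$, is overtwisted on $Y'$, and is homotopic to $\alpha'$ as an almost contact structure relative to a neighborhood of $Y\setminus Y'$. By Theorem~\ref{thm:BEM}(b), there is a path of contact forms $\alpha'_t$ from $\alpha'$ to $\alpha''$ which is constant outside $Y'$.

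Finally, deform $\omega_p$ by requiring that $c_p^\#\omega_p=\omega_{\alpha'_t}$ on $Y\times S^1$. At the end we have $c_p^\#\omega_p=\omega_\st=c_p^\#\sigma_p$ on $H_1\times S^1$. All three deformations are compactly supported in $X$.
\end{proof}

We can now prove the covering homotopy property. Norms refer to a fixed Riemannian metric.

\begin{proposition}[Extension of deformations]\label{prop:lift}
Let $\alpha$ be a contact form on $D_1$ which is overtwisted on $\Int D_1$. Let $\omega_p$, $p\in P$, be $\eta$-symplectic forms on $N$, all equal to $\omega_\alpha$ on $Z$. Let $\sigma_{p,s}$, $(p,s)\in P\times[0,1]$, be $\eta$-symplectic forms on $C$ with $\sigma_{p,0}=\omega_p$ near $\Sigma$.

Then, for every $\varepsilon>0$, there are $\eta$-symplectic forms $\omega_{p,s}$ on $N$ with $\omega_{p,0}=\omega_p$, and a neighborhood of $\Sigma$ in $N$ on which
\begin{enumerate}
\item[(i)] $|\omega_{p,s}-\sigma_{p,s}|<\varepsilon$ for all $(p,s)$;
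\item[(ii)] $\omega_{p,s}=\sigma_{p,s}$ if $s\in\{0,1\}$, and for all $s$ if the path $\sigma_{p,\cdot}$ is constant.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a rotation-invariant symplectic trivialization of $(TZ,\omega_\alpha)$. Since $N$ deformation retracts onto $Z$, it extends to a family of symplectic trivializations of $(TN,\omega_p)$. We restrict these to $\Sigma$ and carry them along the paths $\sigma_{p,\cdot}$.

\medskip\noindent
\textbf{1. Decomposition into elementary moves.}
Fix $\bar s\in[0,1]$. Every point of $\Sigma$ lies on a loop in $\Sigma$ of period $a$. Apply Lemma~\ref{lem:adapted} to $\sigma_{p,\bar s}$ and $q$, for each $(p,q)\in P\times\Sigma$. By compactness, we obtain finitely many pairs $(O_j,\mathcal U_j)$ as in that lemma and cubes $Q_j\subset P$, $1\le j\le m$, such that
\begin{itemize}
\item $\mathcal U_j$ has $C^0$-diameter less than $\varepsilon$, and $\sigma_{p,\bar s}\in\mathcal U_j$ for $p\in Q_j$;
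\item the sets $\Int Q_j\times O_j$ cover $P\times\Sigma$, the interior of $Q_j$ being taken in $P$.
\end{itemize}
Choose functions $\rho_j$ on $P\times C$, compactly supported in $\Int Q_j\times O_j$, whose sum is $1$ near $P\times\Sigma$. For $s,s'\in[0,1]$ and $t_1,\dots,t_m\in[0,1]$, consider the forms
\begin{equation}\label{eq:moves}
\sigma_{p,s}+\sum_{j=1}^m t_j\,d_\eta\bigl(\rho_j(p,\cdot)\,K(\sigma_{p,s'}-\sigma_{p,s})\bigr).
\end{equation}
When all $t_j=1$, this form equals $\sigma_{p,s'}$ near $\Sigma$. As $s,s'\to\bar s$, the forms \eqref{eq:moves} converge to $\sigma_{p,\bar s}$ in $C^\infty$, uniformly in $p$ and in the $t_j$. Hence $\bar s$ has a neighborhood $J$ such that, for every $j$, they belong to $\mathcal U_j$ whenever $p\in Q_j$ and $s,s'\in J$.

Choose $0=s_0<s_1<\dots<s_l=1$ so that each interval $[s_i,s_{i+1}]$ lies in one of these neighborhoods $J$. Over this interval, replace the path $\sigma_{p,\cdot}$ by the path \eqref{eq:moves} with $(s,s')=(s_i,s_{i+1})$, in which $t_1,\dots,t_m$ are raised from $0$ to $1$ one after another. We obtain a finite sequence of \emph{moves}
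\[
\sigma_p\ \rightsquigarrow\ \sigma_p+t\beta_p,\qquad t\in[0,1].
\]
Each move comes with data $(Q,O,\mathcal U)$ and has the following properties:
\begin{itemize}
\item $\beta_p$ is $d_\eta$-closed and supported in $O$;
\item $\beta_p=0$ for $p$ outside a compact subset $Q'\subset\Int Q$;
\item $\sigma_p+t\beta_p\in\mathcal U$ for $p\in Q$.
\end{itemize}
Near $\Sigma$, each move begins where the preceding one ends. The number of moves is now fixed, before anything has been done inside $N$.

\medskip\noindent
\textbf{2. Extension of the moves.}
For each move, reserve a Lutz tube of the form \eqref{eq:subtube} in $\Int Z$, these tubes being pairwise disjoint. They commute with rotations, so they have index zero. We extend the moves in turn, carrying the trivialization of $TN$ along.

Suppose that the earlier moves have been extended. Thus the current forms $\omega_p$ on $N$ agree near $\Sigma$ with the initial forms $\sigma_p$ of the next move, and nothing has changed near the tubes reserved for this move and the later ones. Let $\ell$ be the tube reserved for this move, and let $X$ be the complement in $\Int N$ of the later tubes. For $p\in Q$, let $c_p=c_{\sigma_p}$ be the adapted tube given by Lemma~\ref{lem:adapted}.

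The tube $\ell$ still has index zero. Along $\Sigma$, the path followed so far and the original path $\sigma_{p,\cdot}$ lie, at each time, in a common convex set of nondegenerate forms. They therefore carry the initial trivialization to homotopic ones, and $c_p$ has index zero too.

Lemma~\ref{lem:key} gives a deformation $\omega_{p,t}$ for $p\in Q$. Choose $\kappa:P\to[0,1]$ supported in $\Int Q$ and equal to $1$ on $Q'$, and perform the deformation $\omega_{p,t\kappa(p)}$, understood to be constant for $p\notin Q$. It changes nothing near $\Sigma$ or near the later tubes. At its end,
\[
\omega_p=\sigma_p\quad\text{on }N\cap O,\qquad p\in Q' .
\]
We continue with the path $\omega_p+t\beta_p$. Wherever $\beta_p\ne0$, this form equals $\sigma_p+t\beta_p$, so it is nondegenerate on all of $N$. This extends the move and completes the induction.

We perform the moves belonging to $[s_i,s_{i+1}]$ during that interval of time. Property (i) follows from the bound on the diameters of the sets $\mathcal U_j$. Property (ii) holds by construction, since all the $\beta_p$ vanish when $\sigma_{p,\cdot}$ is constant.
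\end{proof}

\section{Proofs of the main theorems and geometric consequences}\label{section5}

\begin{proof}[Proof of Theorem~\ref{thm:hp}]
Extend $\lambda_p$ to all $p\in P$ with a cutoff function. We obtain formal solutions $(\Omega_p,\lambda_p)$ which equal $(\omega_*,0)$ outside $A$ and are holonomic for $p$ near $\partial P$. We must deform them into holonomic ones, with compact support and with no change for $p$ near $\partial P$.

\medskip\noindent
\textbf{1. Reduction to a solid torus.}
In $X\setminus A$ there is a tube for $\omega_*$ of type $(D_4,\alpha)$, with $\alpha$ overtwisted on $\Int D_1$. After a conformal change of all the data, we identify its image with $D_4\times S^1$ so that $\eta=a\,du$ and $\omega_*=\omega_\alpha$ there. We use the notation of Section~\ref{section4}.

Let $E$ be an open ball whose closure lies in $\{1<|w|<2\}\times S^1$. The manifold $X\setminus Z$ is connected, so it contains a compact connected domain whose interior contains $A$ and $\overline E$. By Lemma~\ref{lem:gromov}(b), we may assume that the family is holonomic outside $E$. It is still equal to $(\omega_*,0)$ near $Z$.

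\medskip\noindent
\textbf{2. A path of boundary conditions.}
Choose embeddings $g_t:D_4\to D_4$, $t\in[0,1]$, equal to the identity on $D_1$, such that $g_0=\id$ and $g_1(D_4)\times S^1$ lies in a neighborhood of $Z$ on which $\Omega_p=\omega_*$. Let $\kappa:P\to[0,1]$ vanish near $\partial P$ and equal $1$ at every $p$ for which the pair is not holonomic on $X$. Let $\theta:[0,1]\to[0,1]$ equal $1$ near $0$ and vanish near $1$. On $D_4\times S^1$, put
\[
\Omega_{p,s}=(g_{\kappa(p)\theta(s)}\times\id)^*\Omega_p .
\]
These forms are nondegenerate and have the following properties:
\begin{enumerate}
\item[(a)] $\Omega_{p,s}=\Omega_p$ if $s$ is near $1$ or $p$ is near $\partial P$;
\item[(b)] for $s$ near $0$, the form $\Omega_{p,s}$ is $\eta$-symplectic and equals $\omega_\alpha$ on $Z$.
\end{enumerate}
On $\{2<|w|<4\}\times S^1$, the pairs $(\Omega_{p,s},K\Omega_{p,s})$ are formal solutions for the reference form $0$. They are holonomic for $(p,s)$ near the boundary of $P\times[0,1]$. Applying Lemma~\ref{lem:gromov}(a) with $T=\Sigma$, we keep (a) and (b) and arrange in addition that
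\begin{enumerate}
\item[(c)] all the $\Omega_{p,s}$ are $\eta$-symplectic on a collar $C$ of $\Sigma$.
\end{enumerate}

\medskip\noindent
\textbf{3. Extension of this path.}
Apply Proposition~\ref{prop:lift} to $\omega_p=\Omega_{p,0}|_N$ and $\sigma_{p,s}=\Omega_{p,s}|_C$. We obtain $\eta$-symplectic forms $\omega_{p,s}$ on $N$. Let $\chi$ be a cutoff function equal to $1$ near $\Sigma$ and supported in the neighborhood given by the proposition. On $N$, replace $\Omega_{p,s}$ by $\Omega_{p,s}+\chi\,(\omega_{p,s}-\Omega_{p,s})$. For small $\varepsilon$ this form is nondegenerate, by (i). By (ii), nothing changes for $s=0,1$ or for $p$ near $\partial P$. We now have
\[
\omega_{p,0}=\Omega_{p,0}\ \text{ on }N,\qquad \omega_{p,s}=\Omega_{p,s}\ \text{ near }\Sigma .
\]

\medskip\noindent
\textbf{4. The homotopy.}
Let $G_{p,s}$ be the solution of \eqref{eq:G} on $N$ for the path $\Omega_{p,\cdot}$, with $G_{p,1}=\id$. Thus $G_{p,s}^*\Omega_{p,s}=\Omega_p$. The nondegenerate forms
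\[
\Theta_{p,s}=G_{p,s}^*\,\omega_{p,s}
\]
equal $\Omega_p$ near $\Sigma$, and we extend them by $\Omega_p$ outside $N$. We have $\Theta_{p,0}=\Omega_p$. If $s=1$, or if $p$ lies in a sufficiently small neighborhood $P_0$ of $\partial P$, then $G_{p,s}=\id$ and $\Theta_{p,s}$ is $\eta$-symplectic on $X$.

The form $\Theta_{p,s}-\omega_*-d_\eta\lambda_p$ is compactly supported in $\Int N$, so we can put
\[
\lambda_{p,s}=\lambda_p+K(\Theta_{p,s}-\omega_*-d_\eta\lambda_p).
\]
By Lemma~\ref{lem:K}, $\Theta_{p,s}=\omega_*+d_\eta\lambda_{p,s}$ whenever $\Theta_{p,s}$ is $d_\eta$-closed. Moreover, $\lambda_{p,0}=\lambda_p$ for $p$ near $\partial P$. Choose $\kappa':P\to[0,1]$ equal to $0$ near $\partial P$ and to $1$ outside $P_0$. Then $\lambda'_p=\lambda_{p,\kappa'(p)}$ is the required family, and $\Theta_{p,s\kappa'(p)}$ is the required homotopy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
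Since $\eta$ is not exact, there is an embedded loop of positive period. Choose a frame for $\Omega$ along it, and let $b$ be as in \eqref{eq:b}. The forms $b^\#\Omega$ and $\omega_\st$ agree along the core, so linear interpolation with a cutoff makes them agree near the core. After composing $b$ with a dilation and twisting, we may therefore assume that $\Omega$ has a Lutz tube.

Choose two disjoint Lutz tubes, with images $Z_1$ and $Z_2$, in the interior of this tube. In the large tube, $\Omega-\omega_*$ is $d_\eta$-closed, hence equal to $d_\eta\mu$ by Lemma~\ref{lem:K}. Replace $\omega_*$ by $\omega_*+d_\eta(\chi\mu)$, where $\chi$ is supported in the large tube and equals $1$ near $Z_1\cup Z_2$. Then $\Omega=\omega_*$ near $Z_1\cup Z_2$. Because of $Z_1$, Theorem~\ref{thm:hp} applies with $k=0$ on the connected manifold $X\setminus Z_2$. The resulting form is unchanged near $Z_2$, so it is overtwisted.
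\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Suppose that two $\eta$-symplectic forms are conformally isotopic, so that $\phi_1^\#\omega_1=e^g\omega_0$ for an isotopy $\phi_t$. Applying $d_\eta$ gives $dg\wedge\omega_0=0$, so $g$ is constant because $2n\ge4$. By \eqref{eq:cartan}, $[\omega_1]=e^g[\omega_0]$. The formal classes clearly agree. Thus the map is well defined. It is surjective by Theorem~\ref{thm:ext}.

For injectivity, after multiplying one of the forms by a positive constant, it suffices to prove the following assertion.
\begin{quote}
$(\ast)$ If $\omega_0$ and $\omega_1=\omega_0+d_\eta\mu$ are overtwisted $\eta$-symplectic forms in the same formal class, then $\phi_1^\#\omega_1=\omega_0$ for some isotopy $\phi_t$.
\end{quote}
Let $Z_i$ be the image of a Lutz tube for $\omega_i$. The two cores can be made disjoint by an isotopy, and each $Z_i$ can be shrunk towards its core by an ambient isotopy. After pulling $\omega_1$ back by an isotopy, we may therefore assume that $Z_0\cap Z_1=\emptyset$. The cores need not be homotopic, and their periods may differ. We construct a third form which contains both tubes.

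Let $\Omega_s$ be a path of nondegenerate forms from $\omega_0$ to $\omega_1$, and let $\chi:M\to[0,1]$ equal $i$ near $Z_i$. The forms $\Omega_\chi$ and $\omega_0+d_\eta(\chi\mu)$ both equal $\omega_i$ near $Z_i$. The manifold $M\setminus(Z_0\cup Z_1)$ is connected, and $\eta$ is not exact on it. Theorem~\ref{thm:ext} gives an $\eta$-symplectic form
\[
\omega'=\omega_0+d_\eta(\chi\mu+\lambda)=\omega_1+d_\eta\bigl((\chi-1)\mu+\lambda\bigr),
\]
where $\lambda$ vanishes near $Z_0\cup Z_1$, and $\omega'$ is homotopic to $\Omega_\chi$ relative to a neighborhood of $Z_0\cup Z_1$.

The path $\Omega_{t\chi}$, followed by this homotopy, joins $\omega_0$ to $\omega'$ and is constant near $Z_0$. The primitive $\chi\mu+\lambda$ vanishes near $Z_0$. We apply Theorem~\ref{thm:hp} with $k=1$, $\omega_*=\omega_0$ and $A=M\setminus\Int Z_0$. It joins $\omega_0$ to $\omega'$ by a path of nondegenerate forms $\omega_0+d_\eta\lambda'_t$. By symmetry, using $Z_1$, the same holds for $\omega_1$ and $\omega'$. Since $M$ is closed, \eqref{eq:moser} gives $(\ast)$.
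\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:emb}]
Write $\sigma=\omega+d_\eta\mu$ on $W$, extend $\mu$ to $M$, and put $\omega_*=\omega+d_\eta\mu$. Near $W$, the form $\omega_*$ is nondegenerate and homotopic to $\omega$ through nondegenerate forms. Cutting off this homotopy, we obtain a nondegenerate form on $M$ which lies in the formal class of $\omega$ and equals $\omega_*$ near $W$.

Theorem~\ref{thm:ext}, applied on $M\setminus W$, extends $\sigma$ to an overtwisted $\eta$-symplectic form $\omega'$ on $M$ with the same formal class and twisted class as $\omega$. By $(\ast)$, we have $\phi_1^\#\omega=\omega'$ for an isotopy $\phi_t$, and $\phi_1|_W$ is the required embedding.

For the last assertion, embed the ball in $M$ preserving the symplectic orientations, and make $\eta$ vanish near it by a conformal change. All the hypotheses then hold, because the ball is contractible.
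\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
(1) We use the fact that a closed overtwisted contact manifold has no strong symplectic filling. This is due to Gromov and Eliashberg in dimension three, follows from \cite{Nied,BEM} for semipositive fillings, and is proved in general in \cite{SSZ}.

Suppose that $\omega_\alpha$ is overtwisted. Let $\alpha'$ be obtained from $\alpha$ by inserting a multiple of $\alpha_\ot$ in a Darboux cube. The forms $\omega_\alpha$ and $\omega_{\alpha'}$ are $d_\eta$-exact, overtwisted, and in the same formal class. By $(\ast)$, $\phi_1^\#\omega_\alpha=\omega_{\alpha'}$ for an isotopy $\phi_t$. Lift this isotopy to $Y\times\R$, and let $\Phi$ be its final map. The weight of $\phi_1$ is the bounded function $a(u\circ\Phi-u)$. Putting $v=-au$, we have $e^v\omega_\alpha=d(e^v\alpha)$, and hence
\[
\Phi^*d(e^v\alpha)=d(e^v\alpha'),\qquad v\circ\Phi-v\ \text{ is bounded}.
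\]
The completion $\widehat W$ of a strong filling of $Y$ is the union of a compact set and an end $(\{v\ge v_0\},d(e^v\alpha))$. For large $v_1$, the set $\Phi(\{v\ge v_1\})$ lies in this end and has relatively compact complement in $\widehat W$. Thus $\widehat W\setminus\Phi(\{v>v_1\})$ is a strong filling of the overtwisted manifold $(Y,\alpha')$, a contradiction.

By \cite{Boucetta}, a compact connected LCS manifold of dimension at least four, with nonzero Lee form and with a transitive connected Lie group preserving $\omega$, is isomorphic to a product \eqref{eq:model}. Here $\alpha$ is a connection form with symplectic curvature on a circle bundle $Y$ over a closed manifold. If $r$ denotes the radial coordinate of the associated disc bundle, then $d((1+r^2)\alpha)$ extends to a symplectic form on that bundle and fills $Y$ strongly.

(2) Gromov \cite[\S0.4]{Gromov} proved that the standard $\CC^n$ contains no closed exact Lagrangian submanifold, and that for $n\ge2$ some symplectic form on $\R^{2n}$ does admit one. Let $B$ be a closed ball containing this submanifold.

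Let $U\subset\CC^n$ be the universal cover. Since $U$ is convex, its K\"ahler form can be written $dd^c\varphi$. If the LCS manifold were overtwisted, then $B$ would embed conformally in it by Theorem~\ref{thm:emb}. This embedding lifts to $U$. The conformal factor of the lift is constant, since both forms are closed and $2n\ge4$. After rescaling, we may regard $B$ as a symplectic submanifold of $(U,dd^c\varphi)$.

Choose a smooth function $g$ on $\CC^n$, of linear growth and with positive definite Hessian, such that $g<0$ on $B$ and $\{g\le0\}$ is a compact subset of $U$. Let $h$ be a smooth convex function of linear growth which vanishes on $(-\infty,0]$ and has $h'>0$ on $(0,\infty)$. Let $\chi$ be compactly supported in $U$ and equal to $1$ near $\{g\le0\}$. For large $L$, the function $\chi\varphi+L\,h\circ g$ is strictly plurisubharmonic on $\CC^n$. For large $L'$, its regularized maximum with $|z|^2-L'$ defines a K\"ahler form which equals $dd^c\varphi$ near $B$ and is standard outside a compact set. By Moser's argument applied to the linear path, this form is isomorphic to the standard one. Hence $B$ embeds symplectically in the standard $\CC^n$. Since $H^1(B;\R)=0$, the image of the Lagrangian submanifold is exact, a contradiction.
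\end{proof}

The classification also determines the deformation classes when the Lee class is allowed to vary.

\begin{corollary}\label{cor:def}
Two overtwisted LCS structures on a closed connected manifold $M$ are joined by a path of overtwisted LCS structures if and only if they have the same formal class and their Lee classes lie in the same component of $H^1(M;\R)\setminus\{0\}$. In particular, if $b_1(M)\ge2$, these deformation classes are in bijection with $\mathcal J(M)$.
\end{corollary}

\begin{proof}
The conditions are clearly necessary. Fix a formal class and a closed non-exact $\eta$. Choose an overtwisted form $d_\eta\lambda$ in this formal class, and a Lutz tube for it. After a conformal change we have $\eta=a\,du$ on the tube, and by Lemma~\ref{lem:K} we can choose $\lambda=\alpha_\ot$ there. By the same lemma, every class in $H^2_\eta(M)$ has a representative $\beta$ which vanishes on the tube. The forms $d_\eta\lambda+t\beta$ are overtwisted for small $t\ge0$. Hence, by Theorem~\ref{thm:class}, all overtwisted structures with this formal class and Lee class $[\eta]$ lie in one deformation class.

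Every class near $[\eta]$ has a representative $\eta'$ which is close to $\eta$ and is a positive constant multiple of $du$ on the tube. The form $d_{\eta'}\lambda$ is then overtwisted. So the deformation class is a locally constant function of $[\eta]\ne0$.
\end{proof}

\section{Examples}\label{section6}

\subsection{Compact homogeneous LCS manifolds}

Let $M=Y\times S^1$ be one of the manifolds classified in \cite{Boucetta}; for instance, $Y$ may be a lens space $L(d,1)$ or an Aloff--Wallach space. Let $\eta=a\,du$ with $a>0$. By Lemma~\ref{lem:K}, $H^*_\eta(M)=0$. Hence each formal class contains exactly one overtwisted $\eta$-symplectic form, up to conformal isotopy.

The formal class of the homogeneous form $\omega_\alpha$ thus contains at least two structures which are not conformally diffeomorphic. One is $\omega_\alpha$, which is tight. The other is $\Tw(\omega_\alpha,c)$, where $c$ is any standard tube. Up to conformal isotopy, the latter does not depend on $c$, on the homotopy class of its core or on its index, and it is unchanged by further twists.

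\subsection{The four-dimensional manifold $S^3\times S^1$}

Fix an orientation and a rotation-invariant parallelization of $S^3\times S^1$. Formal classes inducing this orientation are homotopy classes of maps to $SO(4)/U(2)=S^2$. Since $H^2(S^3\times S^1;\Z)=0$, such a map lifts through the Hopf fibration. The lift is unique up to homotopy, because the fibre is null-homotopic in $S^3$. For each $a>0$, the positively oriented overtwisted structures with Lee form $a\,du$ are therefore classified by
\[
[S^3\times S^1,S^3]\simeq\pi_3(S^3)\times\pi_4(S^3)\simeq\Z\times\Z/2\Z .
\]
The products \eqref{eq:model} are rotation-invariant, so they lie in $\Z\times\{0\}$. The structures in $\Z\times\{1\}$ are not conformally isotopic to any form $\omega_\alpha$.

\subsection{Inoue surfaces and Oeljeklaus--Toma manifolds}

The Oeljeklaus--Toma manifolds associated with number fields having exactly one complex place, among them Inoue surfaces of type $S_M$, are locally conformally K\"ahler \cite{OT}. Their universal cover is the convex domain $\mathbb H^s\times\CC$, where $\mathbb H$ is the upper half-plane. By Theorem~\ref{thm:tight}, all their locally conformally K\"ahler forms are tight. Twisting any of these forms gives a non-isomorphic LCS structure with the same three invariants, and this overtwisted structure is unique up to conformal isotopy.

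\subsection{Manifolds with contact boundary}

Let $W$ be a compact connected manifold of dimension $2n\ge4$, with a nondegenerate $2$-form which equals a symplectization form $d(e^v\alpha)$ near $\partial W$. Let $\eta$ be a closed non-exact $1$-form vanishing near $\partial W$. Apply Theorem~\ref{thm:ext} on $\Int W$ with $\omega_*=d_\eta(\chi e^v\alpha)$, where $\chi$ is a cutoff function equal to $1$ near $\partial W$. We obtain a $d_\eta$-exact $\eta$-symplectic form on $W$ with the prescribed germ along the boundary. Each boundary component may be convex or concave, and tight or overtwisted, and the contact form is prescribed exactly. For $\eta=0$, Stokes' theorem excludes an entirely concave boundary.

\end{document}
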